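\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem,algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}
\algtext*{EndWhile}\algtext*{EndFor}\algtext*{EndIf}
\setlist{itemsep=2pt,topsep=3pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\tO}{\tilde O}
\newcommand{\tOm}{\tilde\Omega}
\newcommand{\In}{\mathrm{In}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\lin}{\mathsf{in}}
\newcommand{\lout}{\mathsf{out}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\calC}{\mathcal C}
\newcommand{\filter}{\mathsf{filter}}

\title{An $O(n^{11/18+\eps})$-Approximation Algorithm for Directed Steiner Forest:\\ Beating $n^{2/3}$ by Repeated Conditioning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

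\begin{abstract}
\noindent
The input to the Directed Steiner Forest (DSF) problem is an $n$-vertex directed graph with non-negative edge costs and a set of ordered vertex pairs. The task is to buy a cheapest set of edges that contains a directed path for every pair. We give a randomized polynomial-time $O(n^{11/18+\eps})$-approximation algorithm for every fixed $\eps>0$. The best published ratio in terms of $n$ is the $O(n^{2/3+\eps})$ of Berman et al.\ [ICALP'11].

The algorithm has two parts. The first is a reduction to \emph{thin} instances, in which few vertices lie on cheap routes between any two vertices of an optimal path. This lets us count the ways in which two edges can occur on a common optimal path by counting pairs of vertices, however many demands there are.

The second part conditions repeatedly on edges of the optimal solution. We keep a list of candidates for its heavily used edges. In each round, either a greedy purchase makes many junction trees cheap at once, or guessing one optimal edge raises the proportion of correct candidates. The second outcome cannot occur seven times in a row.
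\end{abstract}

\section{Introduction}

An instance of \emph{Directed Steiner Forest} (DSF), also called Directed Steiner Network, consists of a digraph $G=(V,E)$ on $n$ vertices, a cost $c_e\ge0$ for each edge, and $k$ ordered pairs $(s,t)$ of vertices. We look for a minimum-cost edge set that contains a path from $s$ to $t$ for every pair. If all pairs have the same source, this is Directed Steiner Tree (DST).

The two problems are understood to very different degrees. DST has an $O(k^\eps)$-approximation in polynomial time~\cite{CCC}. Grandoni, Laekhanukit and Li~\cite{GLL} obtained the ratio $O(\log^2k/\log\log k)$ in quasi-polynomial time, with a matching conditional lower bound. DSF, in contrast, is as hard as Label Cover~\cite{DK}, and all known ratios are polynomial. In terms of $k$, Chekuri, Even, Gupta and Segev~\cite{CEGS} achieved $O(k^{1/2+\eps})$, which is essentially optimal under a strong planted clique hypothesis~\cite{MRS}. However, $k$ can be of order $n^2$. The first ratio sublinear in $n$ was the $O(n^{4/5+\eps})$ of Feldman, Kortsarz and Nutov~\cite{FKN}. Berman, Bhattacharyya, Makarychev, Raskhodnikova and Yaroslavtsev~\cite{BBMRY} improved it to $O(n^{2/3+\eps})$ in 2011, and a September 2026 paper still lists this as the best known bound~\cite{HLMT}.

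The exponent $2/3$ is the point at which three methods meet. Suppose we aim for ratio $\alpha$, and each path of the optimal solution costs about $\ell=\opt/m$. If $m\le\alpha$, then many pairs share an edge, and a junction tree through that edge is good enough. If a pair has more than $N=n^2/(\alpha m)$ vertices on its cheap paths, then trees around sampled vertices connect it. The remaining pairs are connected by LP rounding, which loses a factor of about $N$. All three estimates are tight when $m=N=\alpha=n^{2/3}$.

\subsection{Our Results and Techniques}

\begin{theorem}\label{thm:main}
For every fixed $\eps>0$, there is a randomized algorithm for DSF with arbitrary non-negative edge costs that runs in expected polynomial time and has approximation ratio $O(n^{11/18+\eps})$.
\end{theorem}

We describe the two parts of the proof informally. Let $\sigma\approx N/\alpha$ be the factor by which LP rounding misses the target ratio.

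The first part is a sequence of greedy purchases. Afterwards, for any two inner vertices $x,y$ of the unbought portion of a typical optimal path, only $O(\sigma)$ vertices lie on cheap routes from $x$ to $y$. Two edges of such a path are then described by their two outermost endpoints and two choices among $O(\sigma)$ vertices. So we can write down a list of $O(n^2\sigma^2)$ \emph{couples} of edges that includes all those occurring on a common optimal path. The first and last unbought edges of a path need separate treatment, and we replace them by objects that we call \emph{links}. Finally, we buy the edges that belong to too many couples.

The second part searches for the heavily used optimal edges, which we call \emph{hubs}. We keep a set of candidates and buy every edge that is coupled with many of them. If the junction trees through the true hubs in the set are now cheap, we have made progress. Otherwise these trees contain many unbought edges, so some unbought optimal edge $f$ is coupled with many true hubs. As $f$ was not bought, it is coupled with few candidates overall. We guess $f$ and keep only the candidates coupled with it. For $\alpha$ slightly above $n^{11/18}$, seven such steps would leave fewer candidates than true hubs among them, which is impossible.

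\subsection{Comparison to Previous Work}

Our starting point is the round-and-condition strategy of~\cite{GLL}, which builds on work of Rothvo{\ss}~\cite{Rot}. There, one conditions a lifted LP solution on a few events at a time, and the authors suggest that this may help with other problems. We condition on a constant number of edges of the optimum. Since these can be enumerated, we need no LP hierarchy.

Junction trees, and the algorithm that finds them, come from~\cite{CEGS}. Connecting pairs with many cheap paths through a sampled vertex comes from~\cite{FKN,BBMRY}. We refine this by also sampling the vertices to which the trees extend.

Shrinking a candidate set by intersecting it with the neighborhood of a guessed element is the ``hair step'' of the log-density framework of Bhaskara et al.~\cite{BCCFV}. Chlamt\'a\v c, Dinitz and Makarychev~\cite{CDM} combined it with the purchase of high-degree elements for Minimum $k$-Union. Their sets are given explicitly, whereas a DSF instance has exponentially many paths. Our contributions are the reduction to a short list of couples, and the use of expensive junction trees to certify that a hair step keeps many true hubs.

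\subsection{Related Work}

For unit costs, Chlamt\'a\v c, Dinitz, Kortsarz and Laekhanukit~\cite{CDKL} gave an $O(n^{3/5+\eps})$-approximation for DSF, and Abboud and Bodwin~\cite{AB} improved the exponent to $4/7$. Planar digraphs admit a polylogarithmic ratio~\cite{CJ}. Hoppenworth et al.~\cite{HLMT} proved a super-polylogarithmic lower bound for the online problem. In undirected graphs, Chlamt\'a\v c~\cite{Chl} recently obtained the ratio $n^{0.3+\eps}$ for the variant in which only a given number of pairs must be connected.

\section{Preliminaries}

We fix a small $\eps>0$, assume that $n$ is large in terms of $\eps$, and set
\[
\alpha=\lceil n^{11/18+\eps}\rceil .
\]
The symbols $\tO$ and $\tOm$ hide factors polylogarithmic in $n$. We prove the ratio $\tO(n^\eps\alpha)$, and Theorem~\ref{thm:main} follows by rescaling $\eps$. We may assume that $G$ has no parallel edges, and that every pair has $s\ne t$ and is connected by $G$. We write $c(X)=\sum_{e\in X}c_e$.

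\paragraph{Junction Trees.}
An edge set $J$ is a \emph{junction tree} for a non-empty set $S$ of pairs if there is a vertex $v$ such that, for every $(s,t)\in S$, it contains a path from $s$ to $v$ and a path from $v$ to $t$. Its \emph{density} is $c(J)/|S|$.

\begin{theorem}[\cite{CEGS}]\label{thm:junction}
For every fixed $\delta>0$, there is a polynomial-time algorithm that, given a DSF instance with $k$ pairs, finds a junction tree whose density is $O(k^\delta)$ times the minimum.
\end{theorem}

We take $\delta=\eps/2$, so the loss is $O(n^\eps)$. Density \emph{relative to} an edge set $F$ is computed with the edges of $F$ given cost zero.

\paragraph{Greedy Purchases.}
Suppose a potential never decreases and stays in $[0,M]$, and we buy an edge $e$ only when doing so raises the potential by more than $\theta c_e$. Then we spend at most $M/\theta$ in total. We use this observation several times.

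\section{Reducing Directed Steiner Forest to Thin Instances}

\subsection{Phases and Scales}

The algorithm works in phases, each of which has the following guarantee.

\begin{theorem}\label{thm:phase}
Given a set $K$ of $k$ pairs, we can find in expected polynomial time an edge set that connects $\Omega(k/\log n)$ of them. If some edge set $H$ with $c(H)\le k$ connects all of $K$, then our set costs $\tO(n^\eps\alpha k)$.
\end{theorem}

This implies Theorem~\ref{thm:main}. The case $\opt=0$ is trivial. Otherwise, $\opt$ lies between the largest distance of a pair and $n^2$ times that distance, so one of $O(\log n)$ values $\tau$ satisfies $\opt\le\tau\le2\opt$. For each value, we repeatedly apply Theorem~\ref{thm:phase} to the $k$ pairs that are still unconnected, with costs multiplied by $k/\tau$. After $O(\log^2n)$ phases all pairs are connected, and for the right $\tau$ each phase costs $\tO(n^\eps\alpha\tau)$. We return the cheapest outcome.

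From now on we fix $K$ and $H$. The set $H$ appears only in the analysis. Let
\[
I=\lceil\log_2k\rceil,\qquad \gamma=\frac1{I+1},\qquad \ell_i=\frac{k}{2^i}\quad(0\le i\le I).
\]
We build edge sets $\emptyset=F_0\subseteq F_1\subseteq\dots\subseteq F_I$, spending $\tO(\alpha k)$ in each step. For a pair $p=(s,t)$, let $z_i(p)$ be the minimum of $c(P\setminus F_i)$ over all paths $P$ from $s$ to $t$ in $H\cup F_i$. Call $p$ \emph{critical at scale $i<I$} if $z_i(p)\le\ell_i$ and $z_{i+1}(p)>\ell_i/2$. Since $z_0(p)\le\ell_0$, every pair is critical at some scale or has $z_I(p)\le\ell_I\le1$. This gives the following claim.

\begin{claim}\label{claim:scale}
Either at least $\gamma k$ pairs have $z_I(p)\le1$, or some scale has at least $\gamma k$ critical pairs.
\end{claim}

The next two subsections construct $F_{i+1}$ from $F_i$. We fix $i$ and put
\begin{equation}\label{eq:param}
\ell=\ell_i,\qquad m=\frac k\ell,\qquad N=\frac{n^2}{\alpha m}=\frac{n^2\ell}{\alpha k},\qquad \sigma=\frac{16N}{\gamma\alpha}.
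\end{equation}
As $n$ is large, $\sigma<N$.

\subsection{Making Intervals Thin}

Let $d$ be the distance in $G$ when the edges of $F_i$ have cost zero. It does not change during the scale. Write $x\to_jy$ if $d(x,y)\le j\ell$. For vertices $x,y$ and a pair $p=(s,t)$, define
\[
I(x,y)=\{v: x\to_1v\to_1y\},\qquad V_p=\{v: s\to_2v\to_2t\}.
\]

We maintain a set $F\supseteq F_i$ of bought edges and a set $R$ of \emph{reserve} edges. We will pay for only a small sample of the reserve. Let $A_s$ be the set of vertices reachable from $s$ in $F$, and let $B_t$ be the set of vertices that reach $t$ in $F$. Allowing one more step along a reserve edge gives
\[
A_s^+=A_s\cup\{h:(u,h)\in R,\ u\in A_s\},\qquad
B_t^+=B_t\cup\{h:(h,u)\in R,\ u\in B_t\}.
\]
For a fixed pair $p=(s,t)$, let $a(v)$ and $a^+(v)$ count the vertices $u$ with $u\to_2v$ in $A_s$ and in $A_s^+$, respectively. Similarly, let $b(v)$ and $b^+(v)$ count the vertices $u$ with $v\to_2u$ in $B_t$ and in $B_t^+$. With $x_+=\max\{x,0\}$, define
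\[
\Psi_p=\sum_{v\in V_p}\bigl(\min\{a(v),2b(v)\}+\min\{b(v),2a(v)\}\bigr)
+\sum_{v\in B_t}(a^+(v)-\sigma)_+ +\sum_{v\in A_s}(b^+(v)-\sigma)_+ .
\]
Every $v\in V_p$ has $a(v),b(v)\ge1$, so $\Psi_p\ge|V_p|$. Let $\pi_p=2N$ if $F$ connects $p$, and let $\pi_p=\min\{\Psi_p,2N\}$ otherwise. Our two potentials are
\[
\Pi=\sum_{p\in K}\pi_p,\qquad
\Phi=\sum_{p=(s,t)\in K:\ |V_p|<N}\bigl(|A_s^+\cap V_p|+|B_t^+\cap V_p|\bigr).
\]
Both lie in $[0,2kN]$, and every term is non-decreasing as $F$ and $R$ grow. Starting from $F=F_i$ and $R=\emptyset$, we apply the following rules until neither applies.
\begin{enumerate}[label=(R\arabic*),leftmargin=*]
\item If adding an edge $e$ to $F$ raises $\Pi$ by more than $c_eN/\alpha$, add it.
\item If adding an edge $e$ to $R$ raises $\Phi$ by more than $c_e\gamma/16$, add it.
\end{enumerate}
The first rule spends at most $2\alpha k$. The second gives $c(R)\le32kN/\gamma=2\sigma\alpha k$.

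\emph{From now on, $A_s,B_t,A_s^+,B_t^+$, the counts $a,b,a^+,b^+$, and $\Psi_p$ keep the values they have at this moment.} Let
\[
\In_s(y)=\{w\in A_s^+:w\to_1y\},\qquad \Out_t(x)=\{w\in B_t^+:x\to_1w\}.
\]
A pair is \emph{saturated} if $\Psi_p\ge N$.

\paragraph{Saturated Pairs.}
These pairs can be served by junction trees once a sample of the reserve is bought. The proof is in Appendix~\ref{app}.

\begin{lemma}\label{lem:saturated}
In expected polynomial time we can find $R'\subseteq R$ with $c(R')=\tO(\alpha k)$ and the following property. Every set of at least $\gamma k/4$ saturated pairs has a subset with a junction tree of density $\tO(\alpha)$ relative to $F\cup R'$.
\end{lemma}

\paragraph{Unsaturated Pairs.}
Let $p=(s,t)$ be critical and unsaturated. Fix a path $P_p$ from $s$ to $t$ in $H\cup F_i$ with $c(P_p\setminus F_i)\le\ell$. Then $x\to_1y$ whenever $x$ equals or precedes $y$ on $P_p$. The set $F$ does not connect $p$, because $F$ will be contained in $F_{i+1}$ and $z_{i+1}(p)>0$.

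Let $u$ be the last vertex of $P_p$ in $A_s$, and let $u'$ be the first later vertex in $B_t$. Let $e_p=(u,h)$ and $e_p'=(h',u')$ be the first and last edges of the subpath from $u$ to $u'$. Since $h\notin A_s$ and $h'\notin B_t$, both edges lie in $H\setminus F$, and both cost at most $\ell$. The vertices strictly between $u$ and $u'$ are the \emph{inner} vertices of $p$.

We call $p$ \emph{good} if $h\in A_s^+$, $h'\in B_t^+$, and adding either one of $e_p,e_p'$ to $F$ would raise $\pi_p$ by at most $\sigma$.

\begin{lemma}\label{lem:good}
All but at most $\gamma k/4$ of the critical pairs are saturated or good. A good pair $p=(s,t)$ has the following properties.
\begin{enumerate}[label=(\ref{lem:good}\alph*),leftmargin=*]
\item The vertices $h$ and $h'$ are inner, $|V_p|<N$, and $\sigma\ge1$.
\item If $x,y$ are inner and $x$ equals or precedes $y$, then $|I(x,y)|\le2\sigma$.
\item If $y$ is inner, then $|\In_s(y)|\le2\sigma$ and $|\Out_t(y)|\le2\sigma$.
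\end{enumerate}
\end{lemma}

\begin{proof}
Since (R1) does not apply, the increases of $\pi_p$ caused by $e_p$, summed over the unsaturated critical pairs, total at most $\sum_{e\in H}c_eN/\alpha\le kN/\alpha$. So the increase exceeds $\sigma$ for at most $kN/(\alpha\sigma)=\gamma k/16$ pairs. If $h\notin A_s^+$, then adding $e_p$ to $R$ would raise the term of $p$ in $\Phi$ by at least one. Since (R2) does not apply, this happens for at most $\gamma k/16$ pairs. The same two bounds hold for $e_p'$, which proves the first statement.

Now let $p$ be good. We have $|V_p|\le\Psi_p=\pi_p<N$ and $\sigma<N$. Hence adding $e_p$ or $e_p'$ to $F$ does not connect $p$, and it raises $\Psi_p$ by at most $\sigma$. In particular $h\ne u'$, so $h$ and $h'$ are inner.

Let $v\in I(x,y)$, with $x,y$ as in (b). Then $v\in V_p$ and $h\to_2v\to_2h'$. Suppose $a(v)\le b(v)$. Adding $e_p$ puts $h$ into $A_s$, so it raises $a(v)$ by at least one. Since $a(v)+1\le2b(v)$, it also raises $\min\{a(v),2b(v)\}$ by at least one. So at most $\sigma$ vertices of $I(x,y)$ have $a(v)\le b(v)$. Using $e_p'$ instead, at most $\sigma$ of them have $b(v)\le a(v)$. This proves (b). Taking $x=y=v=h$ shows that $\sigma\ge1$, which completes (a).

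Adding $e_p'$ puts $h'$ into $B_t$, which adds a term of at least $(a^+(h')-\sigma)_+$ to $\Psi_p$. Therefore $a^+(h')\le2\sigma$. If $y$ is inner, then every $w\in\In_s(y)$ has $w\to_2h'$, so $|\In_s(y)|\le2\sigma$. The bound on $\Out_t(y)$ is symmetric.
\end{proof}

We now add $R'$ to $F$. If $\sigma<1$, there are no good pairs, and we set $F_{i+1}=F$. Otherwise we continue as follows.

\subsection{Construction of the Thin Instance}

\paragraph{Links.}
A link is a piece that a solution may need. It is \emph{closed} by an edge set as specified below, and is \emph{open} under that set otherwise. Only edges of cost at most $\ell$ can \emph{realize} a link.
\begin{itemize}
\item Every edge $e$ with $c_e\le\ell$ is an \emph{edge link}. It is closed by any set that contains $e$, and it is realized by $e$.
\item For a source $s$ and $h\in A_s^+$ with $|\In_s(h)|\le2\sigma$, there is a link $\lin(s,h)$. It is closed by any set that contains a path from $s$ to $h$. It is realized by the edges $(u,h)$ with $u\in A_s$.
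\item For a sink $t$ and $h'\in B_t^+$ with $|\Out_t(h')|\le2\sigma$, there is a link $\lout(h',t)$. It is closed by any set that contains a path from $h'$ to $t$. It is realized by the edges $(h',u')$ with $u'\in B_t$.
\end{itemize}
Adding a realizer of a link to any superset of $F$ closes that link. Each link has at most $2\sigma$ realizers. For instance, the tail of a realizer of $\lin(s,h)$ lies in $\In_s(h)$.

\paragraph{Couples.}
Call $(x,y)$ \emph{thin} if $|I(x,y)|\le2\sigma$. A \emph{couple} is an ordered pair of links of one of the following types, taken in either order.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item Edge links $(x,y)$ and $(x',y')$, where $(x,y')$ is thin and $y,x'\in I(x,y')$.
\item A link $\lin(s,h)$ and an edge link $(x,y)$, where $|\In_s(y)|\le2\sigma$, $h\in\In_s(y)$, $(h,y)$ is thin, and $x\in I(h,y)$.
\item An edge link $(x,y)$ and a link $\lout(h',t)$, where $|\Out_t(x)|\le2\sigma$, $h'\in\Out_t(x)$, $(x,h')$ is thin, and $y\in I(x,h')$.
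\item Links $\lin(s,h)$ and $\lout(h',t)$, where $p=(s,t)\in K$, $|V_p|<N$, $h'\in V_p$, $|\In_s(h')|\le2\sigma$, and $h\in\In_s(h')$.
\end{enumerate}
Couples of types (i)--(iii) have weight $\ell$, and couples of type (iv) have weight $\alpha$. We write $\wt$ for total weight.

Up to order, each of the first three types has at most $4n^2\sigma^2$ couples. To see this, choose $(x,y')$, $(s,y)$ or $(x,t)$ first, and then choose each of the other two vertices in at most $2\sigma$ ways. Up to order, type (iv) has at most $2kN\sigma$ couples, of total weight at most $2\alpha kN\sigma=2n^2\ell\sigma$. Hence all couples together weigh at most
\[
Z=28n^2\ell\sigma^2 .
\]

\paragraph{Buying Heavy Edges.}
Let $\calC(e)$ be the set of couples whose first link is realized by $e$ and is open under the current $F$. While some edge has $\wt(\calC(e))>c_eZ/(\alpha k)$, we add it to $F$. This closes the first links of all couples in $\calC(e)$, so each couple is charged at most once, and we spend at most $\alpha k$.

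We let $F_{i+1}$ be the resulting set. From now on $F=F_{i+1}$, and $\calC(e)$ refers to this set. Let $E_\ell=\{e\notin F:c_e\le\ell\}$. The set $F$, the links and the couples form the \emph{thin instance} of scale $i$.

The \emph{links of a good pair} $p=(s,t)$ are $\lin(s,h)$, $\lout(h',t)$, and the edges of $P_p\setminus F_i$ that join two inner vertices. These are links by Lemma~\ref{lem:good}. Each link $\lambda$ of $p$ has a \emph{true realizer} $r_p(\lambda)\in H$, which is $e_p$, $e_p'$, or the edge itself, respectively. Let $Y_p\subseteq E_\ell\cap H$ be the set of true realizers of those links of $p$ that are open under $F$.

\begin{lemma}\label{lem:thin}
The thin instance has the following properties, for every good pair $p=(s,t)$.
\begin{enumerate}[label=(\ref{lem:thin}\alph*),leftmargin=*]
\item Let $\lambda$ be a link of $p$. If $F'\supseteq F$ closes all other links of $p$, then $F'\cup\{r_p(\lambda)\}$ contains a walk from $s$ to $t$ through $r_p(\lambda)$.
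\item $c(Y_p)>\ell/2$.
\item Any two distinct links of $p$, in either order, form a couple. This couple has weight $\ell$, or else it has weight $\alpha$ and is not formed by two links of any other pair.
\item Every $e\in E_\ell$ has $\wt(\calC(e))\le2\alpha\ell\sigma^3$, and $\sum_{e\in E_\ell}\wt(\calC(e))\le56n^2\ell\sigma^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), go from $s$ to $h$, follow $P_p$ to $h'$, and then go to $t$. If $\lambda=\lin(s,h)$, the first part uses a path in $F$ from $s$ to $u\in A_s$, followed by $e_p$. The case $\lambda=\lout(h',t)$ is symmetric.

The set $F\cup Y_p$ closes all links of $p$, so it connects $p$. Hence $c(Y_p)\ge z_{i+1}(p)>\ell/2$, which is (b).

Property (c) follows from Lemma~\ref{lem:good} and the fact that a couple of type (iv) determines $s$ and $t$.

For (d), no heavy edge remains, so $\wt(\calC(e))\le\ell Z/(\alpha k)=28\ell\sigma^2N\le2\alpha\ell\sigma^3$. Each couple belongs to at most $2\sigma$ of the sets $\calC(e)$, so their weights sum to at most $2\sigma Z$.
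\end{proof}

\paragraph{Wrapping up.}
Given a set $K'\subseteq K$, define the \emph{density} of an edge set $X$ as $c(X\setminus F)$ divided by the number of pairs of $K'$ that $F\cup X$ connects. Section~\ref{sec:algo} proves the following theorem.

\begin{theorem}\label{thm:thin}
Given the thin instance and $K'\subseteq K$, we can compute a list of edge sets in polynomial time. If $K'$ contains at least $\gamma k/4$ good pairs, then some set in the list has density $\tO(n^\eps\alpha)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:phase}]
We build $F_0,\dots,F_I$, each of cost $\tO(\alpha k)$. We then compute $I+1$ solutions and return the cheapest.

The first solution consists of $F_I$ and shortest paths, relative to $F_I$, for the $\lceil\gamma k\rceil$ pairs for which these paths are cheapest. In the first case of Claim~\ref{claim:scale}, it costs at most $c(F_I)+k$.

There is one more solution for each scale $i<I$. It starts as $F=F_{i+1}$, and we extend it until it connects at least $\gamma k/4$ pairs. In each step, let $K'$ be the set of pairs that it does not yet connect. We compute a junction tree for $K'$ relative to $F$ by Theorem~\ref{thm:junction}, and, if $\sigma\ge1$, the list of Theorem~\ref{thm:thin}. We add the set of least density among these. Every step connects a new pair.

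Suppose that scale $i$ has at least $\gamma k$ critical pairs. Before each step, fewer than $\gamma k/4$ of them are connected, and at most $\gamma k/4$ are neither saturated nor good. So $K'$ contains at least $\gamma k/4$ saturated pairs or at least $\gamma k/4$ good pairs. By Lemma~\ref{lem:saturated} or Theorem~\ref{thm:thin}, the step pays $\tO(n^\eps\alpha)$ for each newly connected pair. The total cost is $\tO(n^\eps\alpha k)$.
\end{proof}

\section{Approximation Algorithm for Thin Instances}\label{sec:algo}

This section proves Theorem~\ref{thm:thin}. It uses the thin instance only through Lemma~\ref{lem:thin} and the fact that a realizer closes its link.

\subsection{The Algorithm}

For an edge set $X$ and edges $e\in E_\ell$ and $f\in E$, let $W_X(e,f)$ be the weight of the couples in $\calC(e)$ whose second link is realized by $f$ and is open under $F\cup X$. For $U\subseteq E_\ell$, let
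\[
M(U)=\sum_{e\in U}\wt(\calC(e)).
\]
Our list consists of a junction tree for $K'$ relative to $F$, found by Theorem~\ref{thm:junction}, and all sets output by $\filter(E_\ell,0)$. In Algorithm~\ref{alg}, $U$ is the set of candidate hubs, and $\beta$ is a guess for the number of pairs that use true hubs in $U$.

\begin{algorithm}[ht]
\caption{$\filter(U,j)$}\label{alg}
\begin{algorithmic}[1]
\For{each power of two $\beta$ with $1\le\beta\le2k$}
  \State $X\gets\emptyset$
  \While{some edge $f$ has $\sum_{e\in U}W_X(e,f)>c_f\,M(U)/(\alpha\beta)$}\label{line:buy}
    \State add $f$ to $X$
  \EndWhile
  \State $X'\gets X$; output $X'$
  \While{$F\cup X'$ leaves some pairs of $K'$ unconnected}\label{line:junction}
    \State apply Theorem~\ref{thm:junction} to these pairs, relative to $F\cup X'$
    \State add the junction tree to $X'$; output $X'$
  \EndWhile
  \If{$j<6$}
    \For{each edge $f$ with $c_f>0$ and each power of two $\omega\in[n^{-3}/2,\,1]$}
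      \State $\filter(\{e\in U:W_X(e,f)\ge\omega c_f\},\ j+1)$
    \EndFor
  \EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

The recursion has constant depth, so the running time is polynomial. Buying $f$ in the loop of line~\ref{line:buy} closes the second link of every couple counted in the sum. So each couple is charged at most once for each set $\calC(e)$, $e\in U$, that contains it, and
\begin{equation}\label{eq:X}
c(X)\le\alpha\beta .
\end{equation}

\subsection{Hubs}

From now on, assume that $K'$ contains a set $S$ of at least $\gamma k/4$ good pairs.

\begin{claim}\label{claim:hubs}
There are an integer $D>\gamma\ell/32$, a set $T_0\subseteq E_\ell$ of \emph{hubs}, and disjoint sets $S_e\subseteq S$ for $e\in T_0$, such that $D\le|S_e|<2D$, $e\in Y_p$ for all $p\in S_e$, and $|T_0|D=\tOm(k)$.
\end{claim}

\begin{proof}
We assign pairs to edges. While at least $|S|/2$ pairs are unassigned, their sets $Y_p$ have total cost more than $\gamma k\ell/16$, by (\ref{lem:thin}b). These sets lie in $H$, and $c(H)\le k$. So some edge $e$ belongs to $Y_p$ for more than $\gamma\ell/16$ unassigned pairs. Let $S_e$ consist of all these pairs. No edge is chosen twice. At the end, round each $|S_e|$ down to a power of two, and keep the value $D$ that accounts for the most pairs.
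\end{proof}

In particular, $\ell=\tO(D)$ and $\ell\le\alpha D$.

By (\ref{lem:thin}a), $F\cup H$ is a junction tree for each $S_e$. Its density relative to $F$ is at most $k/D=\tO(m)$. If $m\le\alpha$, the first set in our list therefore has density $\tO(n^\eps\alpha)$. We may thus assume that $m>\alpha$.

\subsection{Analysis of One Round}

\begin{lemma}\label{lem:round}
Consider a call $\filter(U,j)$ and a non-empty set $T\subseteq U\cap T_0$. Either this call outputs a set of density $O(n^\eps\alpha)$, or there are values $\beta,f,\omega$ in its loop ranges such that $U'=\{e\in U:W_X(e,f)\ge\omega c_f\}$ contains a non-empty set $T'\subseteq T$ with
\[
|T'|=\tOm\Bigl(|T|\,\frac{\alpha}{m}\Bigr)
\qquad\text{and}\qquad
\frac{|U'|}{|T'|}=\tO\Bigl(\frac{k\,M(U)}{\alpha^2|T|^2D^2}\Bigr).
\]
\end{lemma}

\begin{proof}
Consider the iteration with $|T|D\le\beta<2|T|D$, and let $X$ be the set bought in line~\ref{line:buy}.

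Fix a hub $e\in T$. Each $p\in S_e$ has a link $\lambda_p$ that is open under $F$ and has $r_p(\lambda_p)=e$. Let $Y_p'$ be the set of true realizers of the other links of $p$ that are open under $F\cup X$. Define
\[
\mu(e,f)=|\{p\in S_e:f\in Y_p'\}|,\qquad w(e,f)=\min\{c_f,\ \alpha\mu(e,f)\}.
\]
We first show that
\begin{equation}\label{eq:wW}
w(e,f)\le W_X(e,f).
\end{equation}
Each $p\in S_e$ with $f\in Y_p'$ has an open link $\lambda'\ne\lambda_p$ with $r_p(\lambda')=f$. By (\ref{lem:thin}c), $(\lambda_p,\lambda')$ is a couple, and it is counted in $W_X(e,f)$. If one of these couples has weight $\ell$, then $W_X(e,f)\ge\ell\ge c_f$. Otherwise they are $\mu(e,f)$ distinct couples of weight $\alpha$. This proves \eqref{eq:wW}.

Call $e$ \emph{cheap} if $\sum_fw(e,f)\le\alpha|S_e|/2$. We distinguish two cases.

\medskip\noindent\emph{Case 1: at least half of the hubs in $T$ are cheap.}
Let $e$ be cheap. The edges $f$ with $c_f>\alpha\mu(e,f)$ satisfy $\sum_f\mu(e,f)\le|S_e|/2$. So there is a set $S_e'\subseteq S_e$ of at least $D/2$ pairs whose sets $Y_p'$ contain no such edge. Every edge $f$ in these sets has $c_f=w(e,f)$, so their union costs at most $\alpha|S_e|/2<\alpha D$. By (\ref{lem:thin}a), this union, together with $e$ and $F\cup X$, is a junction tree for $S_e'$. Its cost relative to $F\cup X$ is at most $\alpha D+\ell\le2\alpha D$.

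The sets $S_e'$ are disjoint and contain at least $|T|D/4$ pairs in total, and their junction trees cost at most $2\alpha|T|D$ in total. As long as $F\cup X'$ connects fewer than $|T|D/8$ pairs of $K'$, one of these trees has density at most $16\alpha$ for its still unconnected pairs. The loop of line~\ref{line:junction} then pays $O(n^\eps\alpha)$ for each newly connected pair. Consider the first output that connects at least $|T|D/8$ pairs. By \eqref{eq:X}, the set $X$ adds at most $16\alpha$ per pair, so this output has density $O(n^\eps\alpha)$.

\medskip\noindent\emph{Case 2: more than half of the hubs in $T$ are not cheap.}
Then $\sum_{e\in T}\sum_fw(e,f)\ge\alpha|T|D/4$. Only edges $f\in H$ of positive cost contribute, and $c(H)\le k$. So some such edge $f$ satisfies
\[
\sum_{e\in T}\frac{w(e,f)}{c_f}\ \ge\ \xi:=\frac{\alpha|T|D}{4k}.
\]
Each term is at most $1$. The terms smaller than $n^{-3}$ contribute at most $|T|n^{-3}\le\xi/2$. Hence there is a power of two $\omega\in[n^{-3}/2,1]$ such that
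\[
T'=\{e\in T:\ \omega\le w(e,f)/c_f<2\omega\}
\]
satisfies $\omega|T'|=\tOm(\xi)$. Since $\omega\le1$ and $D=\tOm(\ell)$, we get $|T'|=\tOm(|T|\alpha/m)$. By \eqref{eq:wW}, $T'\subseteq U'$.

The loop of line~\ref{line:buy} has stopped, so
\[
\omega c_f|U'|\le\sum_{e\in U}W_X(e,f)\le\frac{c_fM(U)}{\alpha\beta}.
\]
Thus $|U'|/|T'|=\tO\bigl(M(U)/(\alpha\beta\xi)\bigr)$. Substituting $\beta\ge|T|D$ and the value of $\xi$ gives the stated bound.
\end{proof}

\subsection{Bounding the Number of Rounds}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
Suppose that no call outputs a set of density $O(n^\eps\alpha)$. Start from $U_0=E_\ell$ and the set $T_0$ of Claim~\ref{claim:hubs}, and apply Lemma~\ref{lem:round} for $j=0,\dots,6$. We obtain non-empty sets $T_j\subseteq U_j$ for $j\le7$, and the algorithm calls $\filter(U_j,j)$ for every $j\le6$. The first bound of the lemma gives
\begin{equation}\label{eq:cover}
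\frac{k}{|T_j|D}=\tO\bigl((m/\alpha)^j\bigr).
\end{equation}

Let $L_j=|U_j|/|T_j|\ge1$. By (\ref{lem:thin}d), $M(U_0)=O(n^2\ell\sigma^3)$. The second bound of the lemma and \eqref{eq:param} give
\[
L_1=\tO\Bigl(\frac{n^2\ell\sigma^3}{\alpha^2k}\Bigr)=\tO\Bigl(\sigma^3\,\frac N\alpha\Bigr)=\tO(\sigma^4).
\]
For $j\ge1$, (\ref{lem:thin}d) gives $M(U_j)\le2L_j|T_j|\alpha\ell\sigma^3$. Using $\ell=\tO(D)$ and \eqref{eq:cover}, we obtain
\[
L_{j+1}=\tO\Bigl(L_j\cdot\frac{\sigma^3}{\alpha}\cdot\frac{k}{|T_j|D}\Bigr)
=\tO\Bigl(L_j\cdot\frac{\sigma^3}{\alpha}\cdot\Bigl(\frac m\alpha\Bigr)^{j}\Bigr).
\]
We multiply these bounds for $j=1,\dots,6$, and then use $\sigma=\tO(n^2/(\alpha^2m))$ and $m>\alpha$:
\[
L_7=\tO\Bigl(\frac{\sigma^{22}}{\alpha^{6}}\Bigl(\frac m\alpha\Bigr)^{21}\Bigr)
=\tO\Bigl(\frac{n^{44}}{\alpha^{71}m}\Bigr)
=\tO\Bigl(\frac{n^{44}}{\alpha^{72}}\Bigr)
=\tO(n^{-72\eps}).
\]
For large $n$, this contradicts $L_7\ge1$.
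\end{proof}

\section{Discussion and Open Problems}

We have shown that $2/3$ is not the right exponent for DSF, but we have not determined the right one. In particular, we do not reach $O(n^{1/2+\eps})$, and we see no reason for $11/18$ to be optimal. Our techniques also say nothing about polynomial-time polylogarithmic approximation for DST, the main question left in~\cite{GLL}.

The analysis loses in two places. First, each round pays a factor $\sigma^3$. Two of these three factors come from the alternative routes inside a thin interval. If both $\sigma^3$ and $\sigma^4$ in the last proof could be replaced by $\sigma$, three rounds would give the exponent $6/11$. We do not know how to achieve this. Second, each guess may keep only an $\alpha/m$ fraction of the true hubs, which reduces the budget of all later rounds. A way to recover the lost hubs without lengthening the candidate list would improve the exponent further.

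\appendix
\section{The Missing Proof from Section 3}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:saturated}]
Let $\rho=\min\{1,24\ln n/\sigma\}$. Put each vertex into a set $Q$ independently with probability $\rho$, and let $R'$ consist of the edges of $R$ with an endpoint in $Q$. We require the following three conditions.
\begin{enumerate}[label=(Q\arabic*),leftmargin=*]
\item $c(R')\le16\rho\,c(R)$.
\item $|Q|\le8\rho n$.
\item Every set of the form $\{u\in A_s^+:u\to_2v\}$ or $\{u\in B_t^+:v\to_2u\}$ that has more than $\sigma$ elements has at least a $\rho/2$ fraction of its elements in $Q$.
\end{enumerate}
By Markov's inequality, each of (Q1) and (Q2) fails with probability at most $1/8$. Condition (Q3) is trivial if $\rho=1$. Otherwise, by the Chernoff bound, each of the at most $2n^2$ sets violates it with probability at most $e^{-\rho\sigma/8}=n^{-3}$. So all three conditions hold with probability at least $1/2$, and we resample until they do. Since $c(R)\le2\sigma\alpha k$, (Q1) gives $c(R')=\tO(\alpha k)$.

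Let $S$ be a set of at least $\gamma k/4$ saturated pairs. For $p=(s,t)\in S$ and a vertex $v$, consider the following three quantities. Each is taken to be zero when its condition fails.
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item $\min\{a(v),b(v)\}$, if $v\in V_p$.
\item $a^+(v)$, if $v\in B_t$ and $a^+(v)>\sigma$.
\item $b^+(v)$, if $v\in A_s$ and $b^+(v)>\sigma$.
\end{enumerate}
Since $\min\{a,2b\}+\min\{b,2a\}\le3\min\{a,b\}$, the sum of the three quantities over all $v$ is at least $\Psi_p/3\ge N/3$. They are integers between $0$ and $n$. By averaging, there are a vertex $v$, one of the three quantities, a power of two $q\ge1$, and a set $S'\subseteq S$, such that this quantity lies in $[q,2q)$ for every $p\in S'$ and
\[
q|S'|=\tOm(N|S|/n).
\]

We build a random junction tree through $v$. Its expected cost relative to $F\cup R'$ will be $O(n\ell/q)$, and it will serve each $p\in S'$ with probability at least $1/3$.

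For quantity (1), draw two independent vertex sets $X_1$ and $X_2$, each containing every vertex independently with probability $1/q$. Buy a path of $d$-length at most $2\ell$ from each $u\in X_1$ with $u\to_2v$ to $v$. Likewise, buy such a path from $v$ to each $u\in X_2$ with $v\to_2u$. The expected cost is at most $4n\ell/q$. A pair $p\in S'$ is served if $X_1$ contains one of the vertices counted by $a(v)$ and $X_2$ contains one of those counted by $b(v)$. This has probability at least $(1-1/e)^2>1/3$.

For quantity (2), $v$ already reaches $t$ in $F$. By (Q3), at least $\rho q/2$ of the vertices counted by $a^+(v)$ lie in $Q$, and each of these is reachable from $s$ in $F\cup R'$. Put each vertex of $Q$ into $X_1$ independently with probability $\min\{1,2/(\rho q)\}$, and buy paths from $X_1$ to $v$ as before. By (Q2), the expected cost is at most $32n\ell/q$. Each $p\in S'$ is served with probability at least $1-1/e$. Quantity (3) is symmetric.

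In every case, some outcome serves at least one pair and has density at most the ratio of the expected cost to the expected number of served pairs. This ratio is
\[
O\Bigl(\frac{n\ell}{q|S'|}\Bigr)=\tO\Bigl(\frac{n^2\ell}{N|S|}\Bigr)=\tO\Bigl(\frac{\alpha k}{|S|}\Bigr)=\tO(\alpha).\qedhere
\]
\end{proof}

\end{document}
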